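\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bK}{\mathbf K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Fr}{Fr}

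\title[Zagier's conjecture over function fields]{On Bloch groups for Carlitz polylogarithms and Zagier's conjecture over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the precise form of Zagier's polylogarithm conjecture for Artin--Goss $L$-values over $\Fq[\theta]$. To a Galois representation of dimension $d$ over a finite extension of $\Fq$ and an integer $n\geq1$ we attach a Bloch group, defined by an integrality condition and an explicit differential condition. It is free of rank $d$, and the determinant of the Carlitz polylogarithms of any $d$ of its elements is a rational multiple of the $L$-value at $n$. The same elements and the same rational factor give the $v$-adic $L$-value at every finite place. We also prove a converse and give explicit formulas for a family of non-abelian extensions.
\end{abstract}

\maketitle

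\section{Introduction}

\subsection{Background} ${}$\par

The residue at $s=1$ of the zeta function of a number field is, up to elementary factors, a determinant of logarithms of units. Zagier \cite{Zag91} conjectured that its value at an integer $n\geq2$ is likewise a determinant of $n$th polylogarithms.

The weak form of the conjecture only asks for one such determinant. The precise form says which determinants occur. One takes the formal sums $\sum n_i[x_i]$ satisfying an algebraic condition, which for $n=2$ reads
\[ \sum n_i\, x_i\wedge(1-x_i)=0, \]
and divides by the functional equations of the polylogarithm. The polylogarithm should map this \emph{Bloch group} onto a lattice whose covolume gives the zeta value. There are conjectural versions for Artin $L$-functions, following Gross \cite{Gro05}, and for $p$-adic $L$-functions \cite{BBJR09}. In the latter, one rational factor should serve all primes $p$.

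Over $A=\Fq[\theta]$ the subject starts with Anderson and Thakur \cite{AT90}. They wrote the Carlitz zeta value $\zeta_A(n)$ as a linear combination of Carlitz polylogarithms and proved a $v$-adic counterpart. For Dirichlet characters, see \cite{And96,APTR18,Pap}. For an extension $L$ of $\Fq(\theta)$ of degree $d$, the class formula of Taelman and Fang \cite{Tae12,Fan15} expresses the Goss zeta value $\zeta_L(n)$ through the units of the $n$th tensor power $C^{\otimes n}$ of the Carlitz module. Lucas \cite{Luc26} gave a $v$-adic class formula.

These units have rank $nd$, whereas a Bloch group should have rank $d$. The motivic cohomology computed by Gazda and Maurischat \cite{GM22} also has rank growing with $n$. Angl\`es, Ngo Dac and Tavares Ribeiro \cite{ANT20} showed that a submodule of rank $d$ suffices to compute $\zeta_L(n)$, which is essentially the weak form of the conjecture.

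In this paper we formulate and prove the precise form, for all Artin representations and at all places. The part of $x\wedge(1-x)$ is played by the differential $dx$.

\subsection{Statement of the main result} ${}$\par

Let $K=\Fq(\theta)$ and $K_\infty=\Fq((1/\theta))$, with $|\theta|=q$, and let $p$ be the characteristic. Fix $n\geq1$ and a variable $t$. We put
\[ \LL_i=\prod_{j=1}^i(t-\theta^{q^j}),\qquad \ell_i=\LL_i|_{t=\theta},\qquad \rho=q^{nq/(q-1)}. \]
The Carlitz polylogarithm $\Li_n(x)=\sum_{i\geq0}x^{q^i}/\ell_i^n$ converges for $|x|<\rho$.

Let $\F$ be a finite extension of $\Fq$, and put $\bA=\F[\theta]$, $\bK=\F(\theta)$ and $\bK_\infty=\F((1/\theta))$. Let $N/K$ be a finite Galois extension with group $\Gamma$, and let $V$ be a representation of $\Gamma$ of dimension $d$ over $\F$. We allow $p$ to divide $|\Gamma|$. With tensor products over $\Fq$, set
\[ M=(V\otimes\mathcal O_N)^\Gamma,\qquad D=(V\otimes N)^\Gamma,\qquad D_\infty=D\otimes_KK_\infty, \]
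where $\mathcal O_N$ is the integral closure of $A$. By Galois descent $D$ has dimension $d$ over $\bK$. Determinants of $d$ vectors are taken in a fixed $\bA$-basis of $M$.

The $q$th power map of $N$ induces an $\F$-linear map $\tau$ on $M$, $D$ and $D_\infty$. The hyperderivatives $\partial^j$, given by $\partial^j\theta^l=\binom lj\theta^{l-j}$, extend to $N$ and act on $D$. Both $\tau$ and $\partial^j$ act on $D[t]$ through the coefficients.

For a monic prime $P$ of $A$, with inertia group $I_P$ and geometric Frobenius $\Fr_P$, let
\[ e_P(z)=\det\big(1-z^{\deg P}P^{-n}\Fr_P\mid V^{I_P}\big),\qquad L(V,n;z)=\prod_Pe_P(z)^{-1}\in\bK[[z]]. \]
The Artin--Goss $L$-value is $L(V,n)=L(V,n;1)\in\bK_\infty^\times$.

We write a formal sum $\sum a_i[x_i]$, with $a_i\in\bA$ and $x_i\in D$, as the polynomial $F=\sum a_i(t)x_i\in D[t]$. We call $F$ \emph{small} if $\|F\|<\rho$, that is, if its coefficients lie in the disc of convergence at all infinite places (see \S\ref{sec:notation}). We then put
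\[ \Li_n(F)=\sum_{i\geq0}\frac{(\tau^iF)|_{t=\theta}}{\ell_i^n}=\sum a_i\Li_n(x_i)\in D_\infty. \]
Let $\wp=(t-\theta)^n-\tau$. Choose $m\geq1$ with $q^m\geq n$ and put
\[ F^\sharp=\sum_{i=0}^{m-1}(\LL_{m-1}/\LL_i)^n\,\tau^iF\in D[t]. \]

\begin{definition}\label{def:bloch}
Let $\cA_n(V)$ be the set of small $F\in D[t]$ such that
\begin{enumerate}
\item[(B1)] $F\in M[t]+\wp D[t]$,
\item[(B2)] $\sum_{j=1}^{n-1}(t-\theta)^j\,\partial^jF^\sharp\equiv0\pmod{(t-\theta)^n}$.
\end{enumerate}
Let $\cC_n(V)=\{\wp G: G\in D[t],\ \|G\|<\rho^{1/q}\}$. The \emph{Bloch group} of $V$ is
\[ \cB_n(V)=\cA_n(V)/\cC_n(V), \]
on which $a\in\bA$ acts as multiplication by $a(t)$.
\end{definition}

We will see that $\cC_n(V)\subset\cA_n(V)$ and that (B2) does not depend on $m$. For $n=1$ condition (B2) is empty, and for $n=2$ it reads
\[ \sum a_i\,dx_i=0. \]
The submodule $\cC_n(V)$ records the functional equation
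\[ \Li_n(x^q)=\sum_{j=0}^n\binom nj\theta^j\Li_n\big((-\theta)^{n-j}x\big). \]

Let $v$ be a prime of $A$. Condition (B1) lets us define the $v$-adic polylogarithm $\Li_{n,v}$ on $\cB_n(V)$. We write $L_v(V,n)$ for the $v$-adic value of $e_v(z)L(V,n;z)$ at $z=1$. Both are made precise in \S\ref{sec:partb}.

\begin{theorem}\label{thm:main}
Let $V$ and $n\geq1$ be as above.
\begin{enumerate}
\item[(a)] The $\bA$-module $\cB_n(V)$ is free of rank $d$, and $\Li_n$ maps it isomorphically onto a lattice in $D_\infty$. For all $\xi_1,\dots,\xi_d\in\cB_n(V)$ there is $c\in\bK$ such that
\[ \det\big(\Li_n(\xi_1),\dots,\Li_n(\xi_d)\big)=c\,L(V,n). \]
We have $c\neq0$ if and only if the $\xi_j$ are linearly independent.
\item[(b)] For the same $\xi_j$, the same $c$ and every prime $v$ of $A$,
\[ e_v(1)\det\big(\Li_{n,v}(\xi_1),\dots,\Li_{n,v}(\xi_d)\big)=c\,L_v(V,n). \]
\end{enumerate}
\end{theorem}

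The proof runs as follows.
\begin{enumerate}
\item We identify $\cB_n(V)$ with the units of a twist of $C^{\otimes n}$ that are killed by a differential operator.
\item The class formula only computes the norm of $L(V,n)$ from $\F$ to $\Fq$. We give each conjugate of $V$ its own deformation variable, and this separates the factors of the norm.
\item We arrive at one identity between a $d\times d$ determinant and $L(V,n;z)$ in $\bK[[z]]$. We evaluate it at $z=1$ in every completion of $K$.
\end{enumerate}

\subsection{Applications of the main result} ${}$\par

Permutation representations give the conjecture for zeta functions.

\begin{corollary}\label{cor:dedekind}
Let $L/K$ be separable of degree $d$, with $K$-embeddings $\iota_1,\dots,\iota_d$ into $\overline K_\infty$ and discriminant $\Delta_L$. Define $\cB_n(L)$ by taking $M=\mathcal O_L$ and $D=L$. For any linearly independent $\xi_1,\dots,\xi_d\in\cB_n(L)$, and such elements exist, we have
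\[ \zeta_L(n)\in K^\times\cdot\Delta_L^{-1/2}\det\big(\Li_n(\iota_i\xi_j)\big)_{i,j}. \]
\end{corollary}

In Theorem \ref{thm:converse} we show that conditions (B1) and (B2) cannot be relaxed. For instance, a combination of polylogarithms with arguments in $K$ lies in $K\zeta_A(n)$ exactly when a nonzero multiple of it satisfies both. In Proposition \ref{prop:explicit} we write down the $\xi_j$ for all extensions $\theta=g(y)$, with $g$ a monic polynomial of degree at most $p/n$. Section \ref{sec:relations} compares our results with \cite{AT90} and \cite{ANT20}.

\section{Twisted tensor powers of the Carlitz module}

We collect here what we need about logarithms and units. The main external input is Theorem \ref{thm:class}.

\subsection{Notation}\label{sec:notation} ${}$\par

\begin{itemize}
\item $\C_\infty$ is the completion of $\overline K_\infty$. An $\Fq$-linear form on $V$ and a $K$-embedding $N\to\C_\infty$ give a map $D_\infty\to\C_\infty$, which we call a \emph{coordinate}. It turns $\tau$ into the $q$th power.
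\item $\|x\|$ is the largest absolute value of a coordinate of $x\in D_\infty$. Thus $\|\tau x\|=\|x\|^q$. The norm of a polynomial in $t$ is the largest norm of a coefficient.
\item A \emph{parameter} is a pair $(k,z)$, where $k=\Fq(z_1,\dots,z_s)$ is a rational function field with $s\geq0$, and $z$ is a nonzero element of the field $k'=\F\otimes k$.
\item $M_k=k\otimes M$, $D_k=k\otimes D$ and $D_{k,\infty}=D\otimes_Kk((1/\theta))$. We extend $\tau$ by $k$-linearity and continuity, and $\|\cdot\|$ as the Gauss norm for the trivial absolute value on $k$. Then $D_k$ is dense in $D_{k,\infty}$.
\item A \emph{lattice} in a finite-dimensional $k((1/\theta))$-vector space is the $k[\theta]$-span of a basis. The same goes for $k'$.
\end{itemize}

\subsection{Review of the logarithm} ${}$\par

Fix a parameter $(k,z)$ and put $\wp_z=(t-\theta)^n-z\tau$. For $X=M_k$, $D_k$ or $D_{k,\infty}$, or a quotient $M_k/PM_k$, set
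\[ E_z(X)=X[t]/\wp_zX[t],\qquad J(X)=X[t]/(t-\theta)^nX[t]. \]
For $G\neq0$, the polynomial $\wp_zG$ has degree $\deg G+n$ and the same leading coefficient as $G$. So each class $[F]\in E_z(X)$ has a unique representative of degree less than $n$, which we call \emph{reduced}.

Expand reduced representatives in $(t-\theta)^{n-1},\dots,1$. Multiplication by $t$ becomes
\[ (x_1,\dots,x_n)\mapsto(\theta x_1+x_2,\ \dots,\ \theta x_{n-1}+x_n,\ \theta x_n+z\tau x_1). \]
Thus $E_z$ is an Anderson module over $k[\theta]$ with Lie algebra $J$. For $M=A$ and $z=1$ it is $C^{\otimes n}$.

We let $c\in k'((1/\theta))$ act on $J(D_{k,\infty})$ as multiplication by $c(t)$. The powers of $t-\theta$ filter this space with graded pieces $D_{k,\infty}$, so it has dimension $nd$. Determinants of $nd$ vectors are taken in a fixed $\F[t]$-basis of $J(M)$. Evaluation at $t=\theta$ is a linear map $\ev:J(D_{k,\infty})\to D_{k,\infty}$.

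The $\LL_i$ are units modulo $(t-\theta)^n$. Consider the series
\[ \Log_zF=\sum_{i\geq0}z^i\,\frac{\tau^iF}{\LL_i^n}\pmod{(t-\theta)^n}. \]
This form of the logarithm is taken from \cite{ANT20}, and its use for non-reduced $F$ in the presence of the variable $z$ from \cite[\S3]{GN20}. The series is $k'[t]$-linear, and on the image of $\wp_z$ it telescopes:
\begin{equation}\label{eq:telescope}
\sum_{i=0}^rz^i\,\frac{\tau^i(\wp_zG)}{\LL_i^n}=(t-\theta)^nG-z^{r+1}\frac{\tau^{r+1}G}{\LL_r^n}.
\end{equation}
As a formal series in $\tau$, it therefore intertwines the actions of $t$ on $E_z$ and $J$, and its first term is the identity. Hence it is the logarithm of $E_z$.

Its formal inverse is the exponential $\Exp_z=\sum z^i\mathcal E_i$. Here $\mathcal E_i$ is a matrix times $\tau^i$ and does not depend on $(k,z)$. The exponential is entire and $k'[t]$-linear, and it is an isometry near $0$. For the parameter $(\Fq,1)$ we drop all subscripts.

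\begin{lemma}\label{lem:log}
Let $F,G\in D_{k,\infty}[t]$.
\begin{enumerate}
\item If $F$ is small, then $\Log_zF$ converges and $\Exp_z\Log_zF=[F]$.
\item If $\|G\|<\rho^{1/q}$, then $\wp_zG$ is small and $\Log_z\wp_zG=0$.
\item If $F\in D[t]$ is small and $\Log F=0$, then $F\in\cC_n(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write
\[ \LL_i^{-n}=\omega_i\prod_{j=1}^i(-\theta^{q^j})^{-n},\qquad \omega_i=\prod_{j=1}^i(1-t\theta^{-q^j})^{-n}. \]
The $\omega_i$ converge to a unit $\omega$ of $K_\infty[t]/(t-\theta)^n$. Moreover
\begin{equation}\label{eq:size}
\Big\|\tau^ix\prod_{j=1}^i\theta^{-nq^j}\Big\|=\rho\,(\|x\|/\rho)^{q^i}.
\end{equation}
This gives the convergence in (1). By $t$-linearity we may check the identity on constants $F=x$. There it follows from the formal identity, since $\Exp_z$ is entire.

In (2), both $(t-\theta)^nG$ and $\tau G$ are small, because $q^n\rho^{1/q}=\rho$. So the last term of \eqref{eq:telescope} tends to $0$.

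In (3), part (1) gives $F=\wp G$ with $G\in D[t]$. We bound $G$ one coordinate at a time, so we may assume $G\in\C_\infty[t]$. If $\|G\|>\rho^{1/q}$, then $\|F\|=\|\tau G\|>\rho$, which is false. Hence $G=\lambda G_0$ with $\lambda^{q-1}=(-\theta)^n$ and $\|G_0\|\leq1$. Now
\[ F=\lambda^q\big((1-t/\theta)^nG_0-\tau G_0\big),\qquad|\lambda^q|=\rho. \]
Thus $\|G_0-\tau G_0\|<1$, and so $\|G_0-a\|<1$ for some $a\in\Fq[t]$. By \eqref{eq:telescope},
\[ 0=\Log F=-\lim_r\lambda^q\omega_r\,\tau^{r+1}G_0=-\lambda^q\omega\,a(t). \]
Therefore $a=0$ and $\|G\|<\rho^{1/q}$.
\end{proof}

\subsection{Units and the class formula} ${}$\par

The module of units is
\[ U_{k,z}=\{u\in J(D_{k,\infty}):\Exp_zu\in E_z(M_k)\}. \]
The next lemma is the reason why we need no analytic continuation of $\Li_n$.

\begin{lemma}\label{lem:approx}
Every $u\in U_{k,z}$ equals $\Log_zF$ for some small $F\in M_k[t]+\wp_zD_k[t]$.
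\end{lemma}

\begin{proof}
For large $r$, the vector $t^{-r}u$ is so close to $0$ that it equals $\Log_zF_0$ with $F_0\in D_{k,\infty}[t]$ small. Then $F_1=t^rF_0$ is small and $\Log_zF_1=u$. By Lemma \ref{lem:log}(1), $F_1=Q+\wp_zG$ with $Q\in M_k[t]$ and $G\in D_{k,\infty}[t]$. Choose $G'\in D_k[t]$ with $\|G-G'\|<\rho^{1/q}$. By Lemma \ref{lem:log}(2), $F=Q+\wp_zG'$ has the required properties.
\end{proof}

The following theorem is due to Taelman \cite{Tae12} and Fang \cite{Fan15} for $k=\Fq$, and to Demeslay \cite{Dem22} in general. For a $k[\theta]$-module $Y$ of finite dimension over $k$, let $|Y|$ be the monic generator of its Fitting ideal.

\begin{theorem}\label{thm:class}
Let $k=\Fq(z_1,\dots,z_s)$ and $R=k[\theta]$, and let $E$ be an Anderson module with coefficients in $R$. Then $\Lie_E(R)$ and $\Exp_E^{-1}(E(R))$ are lattices in $\Lie_E(k((1/\theta)))$. The determinant of a basis of the second lattice in a basis of the first equals
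\[ \prod_P\frac{|\Lie_E(R/PR)|}{|E(R/PR)|} \]
up to a factor in $k(\theta)^\times$. Here $P$ runs through the monic primes of $A$.
\end{theorem}

The product $L(V,n;z)$ converges to a unit of the Tate algebra $\TT=\bK_\infty\langle z\rangle$. We may therefore substitute any element of $k'$ for its variable.

\begin{corollary}\label{cor:class}
The module $U_{k,z}$ is a $k'[\theta]$-lattice. If $u_1,\dots,u_{nd}\in U_{k,z}$ have nonzero determinant, then
\[ \Nm_{k'/k}\left(\frac{\det(u_1,\dots,u_{nd})}{L(V,n;z)}\right)\in k(\theta)^\times. \]
\end{corollary}

\begin{proof}
The lattice $U_{k,z}$ is stable under $k'$, and a determinant over $k$ is the norm of the determinant over $k'$. So it suffices to compare the Euler factors at the primes $P$ unramified in $N$.

Put $X=M_k/PM_k$ and $f=\deg P$. The presentations of $E_z(X)$ and $J(X)$ show that $|E_z(X)|/|J(X)|$, written in the variable $t$, is the norm of
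\[ \det\nolimits_{k'(t)}\big(1-z(t-\theta)^{-n}\tau\mid X\otimes_kk(t)\big). \]
Over an algebraic closure of $k'$, the space $X$ is the sum of $f$ eigenspaces of $\theta$, and $\tau$ permutes them cyclically. The determinant is therefore that of $1-z^fP(t)^{-n}\tau^f$ on one eigenspace.

Let $\mathfrak P$ be a prime above $P$. By \'etale descent, $M/PM$ is the module of invariants of $V\otimes\mathcal O_N/\mathfrak P$ under the decomposition group, and extending its scalars to $\mathcal O_N/\mathfrak P$ recovers $V\otimes\mathcal O_N/\mathfrak P$. On these invariants $\tau^f$ acts as $\Fr_P\otimes1$. So the determinant is $e_P(z)$, written in the variable $t$.
\end{proof}

\section{The main result}

\subsection{Bloch groups and horizontal units} ${}$\par

For $x\in N$ put
\[ T(x)=\sum_{j<n}\partial^j(x)(t-\theta)^j\in N[t]/(t-\theta)^n. \]
As $N/K$ is separable, $T$ is the unique ring homomorphism with $T(\theta)=t$ and $\ev\circ T=\mathrm{id}$. In particular it commutes with $\Gamma$. It induces a continuous $\bK_\infty$-linear map $T:D_\infty\to J(D_\infty)$ which sends $D$ into $J(D)$.

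Put $\Pi=T\circ\ev$. For $F\in D[t]$ we have
\begin{equation}\label{eq:Pi}
\Pi F=\sum_{j<n}(t-\theta)^j\,\partial^jF.
\end{equation}
The same formula defines a ring endomorphism of $K[t]/(t-\theta)^n$, and $\Pi(gu)=\Pi(g)\Pi(u)$ for $g$ in this ring. With $b=\LL_{m-1}^n$, define
\[ \delta(u)=u-b^{-1}\Pi(bu),\qquad H=\ker\delta\subset J(D_\infty). \]
We call the elements of $H$ \emph{horizontal}.

\begin{lemma}\label{lem:delta}
The operator $\delta$ has the following properties.
\begin{enumerate}
\item It is a $\bK_\infty$-linear projector onto $\ker(\ev)$, it preserves $J(D)$, and it does not depend on $m$. In particular $\ev:H\to D_\infty$ is an isomorphism.
\item We have $\delta(\tau^iF/\LL_i^n)=0$ for all $F\in D[t]$ and $i\geq m$.
\item A small $F\in D[t]$ satisfies {\rm(B2)} if and only if $\Log F\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in N$ and $i\geq m$ we have $T(x^{q^i})=T(x)^{q^i}=x^{q^i}$, since $q^i\geq n$. Hence $\Pi$ fixes $\tau^iF$ and $t-\theta^{q^i}$ for $i\geq m$. It follows that $\Pi$ fixes
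\[ b\,\frac{\tau^iF}{\LL_i^n}=\tau^iF\prod_{j=m}^i(t-\theta^{q^j})^{-n}, \]
which proves (2). Increasing $m$ multiplies $b$ by a unit fixed by $\Pi$, so it does not change $\delta$.

The map $1-\delta$ is linear, factors through $\ev$, and satisfies $\ev\circ(1-\delta)=\ev$. It is thus a projector with kernel $\ker(\ev)$, and (1) follows.

By (2) and continuity, $b\,\delta(\Log F)=F^\sharp-\Pi F^\sharp$. Together with \eqref{eq:Pi} this gives (3).
\end{proof}

\begin{proposition}\label{prop:bloch}
The map $\Log$ induces an isomorphism $\cB_n(V)\simeq U\cap H$, and $\Li_n=\ev\circ\Log$.
\end{proposition}

\begin{proof}
Let $F\in D[t]$ be small. By Lemma \ref{lem:log}(1), $\Log F\in U$ if and only if the reduced representative of $F$ lies in $M[t]$. This is (B1). By Lemma \ref{lem:delta}(3), $F\in\cA_n(V)$ if and only if $\Log F\in U\cap H$. Lemma \ref{lem:approx} gives surjectivity. By Lemma \ref{lem:log}(2) and (3), the kernel is $\cC_n(V)$. The formula for $\Li_n$ holds term by term.
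\end{proof}

\subsection{Proof of the main theorem: Part (a)} ${}$\par

From now on $z$ is a variable, unless we substitute for it. Following the construction of Stark units in \cite{ATR17}, let $\widetilde U$ be the set of formal series
\[ u=\Log_zQ\in J(D)[[z]],\qquad Q\in M[z,t], \]
whose coefficients tend to $0$ in $J(D_\infty)$. It is an $\F[t,z]$-module. By \eqref{eq:telescope} the formal series $\Log_z$ kills $\wp_zD[z,t]$, so we may take $Q$ reduced.

We then have $\Exp_zu=Q$. The left-hand side converges for the Gauss norm, because the exponential is entire. So for any parameter $(k,z_0)$, substituting $z_0$ for $z$ maps $\widetilde U$ into $U_{k,z_0}$. In particular
\begin{equation}\label{eq:special}
u(1)\in U,\qquad\Exp u(1)=Q|_{z=1}.
\end{equation}
We apply $\delta$ and $\ev$ to series in $z$ coefficient by coefficient.

\medskip
\noindent{\bf Step 1.} {\it There are $u_1,\dots,u_{nd}\in\widetilde U$ with $\det(u_1,\dots,u_{nd})\neq0$.}

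Take a basis of the lattice $U_{k,z}$ for $k=\Fq(z)$. By Lemma \ref{lem:approx}, each basis vector is $\Log_zF$ with $F=Q+\wp_zG$ small. After multiplying by a nonzero element of $\Fq[z]$, we have $Q\in M[z,t]$ and $G\in D[z,t]$. By \eqref{eq:size} the coefficients of the power series $\Log_zF$ tend to $0$. As a formal series it equals $\Log_zQ$. Hence it lies in $\widetilde U$.

\medskip
\noindent{\bf Step 2.} {\it The quotient $r(z)=\det(u_1,\dots,u_{nd})/L(V,n;z)$ lies in $\bK(z)^\times$.}

We know that $r$ is a nonzero element of $\TT\cap\bK[[z]]$. Let $\epsilon_1,\dots,\epsilon_s$ be an $\Fq$-basis of $\F$, and let $k=\Fq(z_1,\dots,z_s)$. For $\sigma\in\Gal(\F/\Fq)$ put
\[ y_\sigma=\sum_i\sigma(\epsilon_i)z_i\in k'. \]
The matrix $(\sigma(\epsilon_i))$ is invertible, so the $y_\sigma$ are independent variables and $k'=\F(y_\sigma:\sigma)$. Write $y=y_{\mathrm{id}}$.

Apply Corollary \ref{cor:class} to the parameter $(k,y)$ and the units $u_j(y)$. We obtain nonzero polynomials $f,g\in\bK[y_\sigma:\sigma]$ with
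\[ g\prod_\sigma r^\sigma(y_\sigma)=f, \]
where $r^\sigma$ is obtained by applying $\sigma$ to the coefficients of $r$. Both sides lie in the Tate algebra in the $y_\sigma$, so this is also an identity of formal power series over $\bK$.

View it as an identity of series in the $y_\sigma$ with $\sigma\neq\mathrm{id}$, over the domain $\bK[[y]]$. Compare the lowest terms in the lexicographic order. This gives
\[ \kappa\,g_0(y)\,r(y)=f_0(y), \]
where $f_0,g_0\in\bK[y]$ are nonzero and $\kappa$ is the product of the first nonzero coefficients of the $r^\sigma$ with $\sigma\neq\mathrm{id}$. Since $\kappa\in\bK^\times$, the claim follows.

\medskip
\noindent{\bf Step 3.} {\it There are $u_1,\dots,u_d\in\widetilde U$ and $c(z)\in\bK(z)^\times$ with}
\begin{equation}\label{eq:master}
\delta u_1=\dots=\delta u_d=0,\qquad\det(\ev u_1,\dots,\ev u_d)=c(z)\,L(V,n;z).
\end{equation}

By Lemma \ref{lem:delta}(2), $\delta u$ is a polynomial in $z$ for every $u\in\widetilde U$. Its coefficients lie in $J(D)\cap\ker(\ev)$, which has dimension $(n-1)d$ over $\bK$. So the $nd$ vectors $\delta u_j$ from Step 1 satisfy $d$ independent linear relations over $\bK(z)$.

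We transform the $u_j$ by a matrix over $\bA[z]$ with nonzero determinant, so that $\delta u_1=\dots=\delta u_d=0$. The conclusion of Step 2 remains true. The isomorphism $(\ev,\delta)$ is defined over $\bK$, and it makes the matrix of the $u_j$ block triangular. Hence
\[ \det(u_1,\dots,u_{nd})\in\bK^\times\cdot\det(\ev u_1,\dots,\ev u_d)\cdot\det(\delta u_{d+1},\dots,\delta u_{nd}). \]
The last factor is a nonzero element of $\bK[z]$. This proves \eqref{eq:master}.

\medskip
\noindent{\bf Step 4.} {\it We may assume that $c(1)\in\bK^\times$.}

The determinant in \eqref{eq:master} lies in $\TT$ and $L(V,n)\neq0$, so $c(z)$ has no pole at $1$. Choose $u_1,\dots,u_d$ so that its order at $1$ is minimal, and suppose that $c(1)=0$.

The vectors $u_j(1)$ lie in $U\cap H$. They are dependent over $\bK_\infty$, since $\ev$ is injective on $H$. As $U$ is a lattice, they are dependent over $\bA$. Say $\sum a_j(t)u_j(1)=0$ with $a_1\neq0$.

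Write $u=\sum a_j(t)u_j=\Log_zQ$ with $Q$ reduced. By \eqref{eq:special}, $Q$ is divisible by $1-z$. The coefficients of $u/(1-z)$ are the partial sums of those of $u$, so they tend to $u(1)=0$. Thus $u/(1-z)$ lies in $\widetilde U$ and is killed by $\delta$. Putting it in place of $u_1$ replaces $c(z)$ by $a_1c(z)/(1-z)$. This contradicts minimality.

\medskip
\noindent{\bf Step 5.} By Proposition \ref{prop:bloch} we have $u_j(1)=\Log\eta_j$ with $\eta_j\in\cB_n(V)$. Setting $z=1$ in \eqref{eq:master} gives
\begin{equation}\label{eq:eta}
\det\big(\Li_n(\eta_1),\dots,\Li_n(\eta_d)\big)=c(1)\,L(V,n)\neq0.
\end{equation}
So $U\cap H$ spans $H$. Being contained in the lattice $U$, it is a lattice in $H$. Proposition \ref{prop:bloch} and Lemma \ref{lem:delta}(1) now give the first assertion of (a).

Any $\xi_1,\dots,\xi_d\in\cB_n(V)$ are obtained from the $\eta_j$ by a matrix $B$ over $\bK$. The remaining assertions hold with $c=c(1)\det B$. \qed

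\subsection{Proof of the main theorem: Part (b)}\label{sec:partb} ${}$\par

Let $v$ be a prime of $A$ and put $D_v=D\otimes_KK_v$. We have
\begin{equation}\label{eq:vadic}
\tau^i(vM)\subset v^{q^i}M,\qquad\operatorname{ord}_v(\ell_i)\leq i.
\end{equation}
So the series defining $\Li_n(Q)$ converges in $D_v$ for $Q\in vM[t]$. By \eqref{eq:telescope} it vanishes on $\wp(vM[t])$. It thus defines an $\bA$-linear map on the kernel of $E(M)\to E(M/vM)$.

Since $E(M/vM)$ is finite, this map has a unique $\bA$-linear extension $E(M)\to D_v$. We define $\Li_{n,v}$ as its composition with the map $\cB_n(V)\to E(M)$, $F\mapsto[F]$.

We will show that $e_v(z)L(V,n;z)$ is the quotient of a $v$-adically entire series by a polynomial in $\bK[z]$ that does not vanish at $1$. By definition, $L_v(V,n)$ is the value of this quotient at $z=1$. It is the sum of the series whenever the series converges at $1$. In particular it agrees with the $v$-adic zeta values of Goss \cite[Chapter 8]{Gos96}.

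Keep the $u_j=\Log_zQ_j$ of Step 4, with $Q_j$ reduced. The module $(M/vM)[z,t]/\wp_z$ is free of finite rank over $\Fq[z]$. By the Cayley--Hamilton theorem it is killed by some $a\in\Fq[z,t]$ that is monic in $t$. The reduced representative $Q_j'$ of $aQ_j$ therefore lies in $vM[z,t]$. As formal series,
\[ w_j(z):=\ev\Log_zQ_j'=a(z,\theta)\,\ev u_j. \]
By \eqref{eq:vadic}, $w_j$ is $v$-adically entire. By \eqref{eq:special}, the image of $\eta_j$ in $E(M)$ is $Q_j|_{z=1}$. Hence
\[ w_j(1)=a(1,\theta)\Li_{n,v}(\eta_j),\qquad a(1,\theta)\neq0. \]

Multiplying \eqref{eq:master} by $e_v(z)a(z,\theta)^d$, we get
\[ e_v(z)\det(w_1,\dots,w_d)=c(z)\,a(z,\theta)^d\cdot e_v(z)L(V,n;z). \]
Since $c(1)\in\bK^\times$, this gives the continuation announced above. At $z=1$ it yields
\[ e_v(1)\det\big(\Li_{n,v}(\eta_1),\dots,\Li_{n,v}(\eta_d)\big)=c(1)\,L_v(V,n). \]
The constant is the one in \eqref{eq:eta}. Multiplying by $\det B$ proves (b). \qed

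\section{Applications to zeta values}

\subsection{Zeta functions of finite extensions} ${}$\par

\begin{proof}[Proof of Corollary \ref{cor:dedekind}]
Let $N$ be the Galois closure of $L$, and let $V$ be the permutation representation of $\Gamma$ on $\Gamma/\Gal(N/L)$ over $\Fq$. The coefficient of the trivial coset identifies $M$ with $\mathcal O_L$ and $D$ with $L$.

The sums over the $I_P$-orbits form a basis of $V^{I_P}$. The Frobenius permutes them in cycles whose lengths are the residue degrees of the primes above $P$. Hence
\[ L(V,n)=\prod_{\mathfrak p}\big(1-(\Nm\mathfrak p)^{-n}\big)^{-1}=\zeta_L(n), \]
where $\Nm\mathfrak p$ is the monic generator of the norm of the prime $\mathfrak p$ of $\mathcal O_L$. Passing from a basis of $\mathcal O_L$ to the embeddings $\iota_i$ multiplies determinants by $\Delta_L^{1/2}$. Theorem \ref{thm:main}(a) now applies.
\end{proof}

\subsection{A converse} ${}$\par

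We use the following theorem of Yu \cite{Yu91}. If $u\in\Lie_{C^{\otimes n}}(\C_\infty)$ is nonzero and $\Exp u$ is algebraic over $K$, then the last coordinate $\ev u$ is transcendental over $K$.

\begin{theorem}\label{thm:converse}
For a small $F\in D[t]$, the following are equivalent.
\begin{enumerate}
\item There is a nonzero $a\in\bA$ with $a(t)F\in\cA_n(V)$.
\item For all $\xi_2,\dots,\xi_d\in\cB_n(V)$ we have
\[ \det\big(\Li_n(F),\Li_n(\xi_2),\dots,\Li_n(\xi_d)\big)\in\bK\cdot L(V,n). \]
\end{enumerate}
If they hold, then $F$ itself satisfies {\rm(B2)}.
\end{theorem}

\begin{proof}
Theorem \ref{thm:main} shows that (1) implies (2). Assume (2). By Cramer's rule and \eqref{eq:eta}, $\Li_n(F)$ is a $\bK$-linear combination of the $\Li_n(\eta_j)$. So there are a nonzero $a\in\bA$ and $F'\in\cA_n(V)$ with $\Li_n(a(t)F-F')=0$.

Each coordinate $D_\infty\to\C_\infty$ sends $\Log(a(t)F-F')$ to a logarithm of an algebraic point of $C^{\otimes n}$ that is killed by $\ev$. By Yu's theorem this logarithm is zero. Thus $a(t)\Log F=\Log F'\in U\cap H$, which gives (1).

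Finally, (1) implies $\Log F\in H$, because $H$ is a vector space.
\end{proof}

\begin{example}
Take $D=K$ and $n=2$. The constant polynomial $F=\theta$ is small and satisfies (B1), but $d\theta\neq0$. Hence $\Li_2(\theta)\notin K\zeta_A(2)$.
\end{example}

\subsection{Explicit formulas} ${}$\par

Let $g\in\Fq[y]$ be monic of degree $d$, and let $L=\Fq(y)$ with $\theta=g(y)$. Then $\mathcal O_L=\Fq[y]$ and $L\otimes_KK_\infty=\Fq((1/y))$. The Galois closure of $L/K$ is in general non-abelian.

\begin{proposition}\label{prop:explicit}
Suppose that $n\geq2$ and $p\geq nd$. Put
\[ F_0=1,\qquad F_j=\int_0^y(t-g(s))^{n-1}s^{j-1}\,ds\quad(1\leq j<d). \]
Then $F_0,\dots,F_{d-1}$ define linearly independent elements of $\cB_n(L)$. Consequently, if $y_1,\dots,y_d$ are the roots of $g(y)=\theta$, then
\[ \zeta_L(n)\in K^\times\cdot\frac{\det\big(\Li_n(F_j|_{y=y_i})\big)_{i,j}}{\prod_{i<i'}(y_i-y_{i'})}. \]
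\end{proposition}

\begin{proof}
The integrands have degree at most $nd-2$ in $s$, so the formal integrals exist. The coefficients of $F_j$ lie in $\Fq[y]$ and have degree less than $nd$. Since $|y|=q^{1/d}$, each $F_j$ is small and satisfies (B1).

As $n\leq p$, we may take $m=1$, and $\partial^l=(\partial^1)^l/l!$ for $l<n$. For $j\geq1$,
\[ \partial^1F_j=(t-\theta)^{n-1}y^{j-1}/g'(y). \]
So $(t-\theta)^{n-l}$ divides $\partial^lF_j$ for $1\leq l<n$, which gives (B2). For $F_0$ condition (B2) is clear.

Let $j\geq1$. By \eqref{eq:size}, $|\Li_n(x)-x|<|x|$ for $0<|x|<\rho$. The coefficient of $t^l$ in $F_j$ has degree at most $(n-1-l)d+j$ in $y$. Hence $\Li_n(F_j)$ has degree at most $(n-1)d+j$, and its coefficient in that degree is
\[ \sum_{l=0}^{n-1}\binom{n-1}l\frac{(-1)^l}{j+ld}=\frac{(n-1)!\,d^{n-1}}{j(j+d)\cdots(j+(n-1)d)}\neq0. \]
Also $\Li_n(F_0)$ has degree $0$. These $d$ degrees are distinct modulo $d$, so the values $\Li_n(F_j)$ are independent over $K_\infty$. We conclude by Corollary \ref{cor:dedekind}.
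\end{proof}

\begin{example}
Let $p\geq5$, $g=y^2$ and $n=2$. Then $F_1=ty-y^3/3$, and $\Li_2(1)=\zeta_A(2)$ by Carlitz's formula for power sums. If $\chi$ is the character of $K(\sqrt\theta)/K$, we find
\[ 3\theta\Li_2(\sqrt\theta)-\Li_2(\theta\sqrt\theta)\in K^\times\cdot\sqrt\theta\,L(\chi,2). \]
\end{example}

\section{Relations with earlier work}\label{sec:relations}

\subsection{The work of Anderson and Thakur} ${}$\par

Anderson and Thakur \cite{AT90} constructed a small polynomial $h_n\in A[t]$ such that $\Li_n(h_n)$ is a Carlitz factorial times $\zeta_A(n)$. By Theorems \ref{thm:main} and \ref{thm:converse}, $h_n$ satisfies (B2) and spans $\cB_n(K)\otimes_AK$. So, up to scalars and the functional equation, it is the only small solution of (B1) and (B2).

\begin{example}
For $n=q+1$ we have $h_n=2t^q-t-\theta^q$, and we take $m=2$. Put $w=t-t^q$ and $\varepsilon=(t-\theta)^q$, so that $\varepsilon^2\equiv0$ modulo $(t-\theta)^n$. Then
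\[ h_n^\sharp=(w+\varepsilon)^{q+1}(\varepsilon-w)+\tau h_n\equiv-w^{q+2}+2t^q-t-\theta^{q^2}. \]
The right-hand side is fixed by $\Pi$, as predicted.
\end{example}

Relations between hyperderivatives and the coordinates of logarithms and periods of $C^{\otimes n}$ were found earlier by Papanikolas \cite{Pap} and Maurischat \cite{Mau22}.

\subsection{The work of Angl\`es, Ngo Dac and Tavares Ribeiro} ${}$\par

The reduction from rank $nd$ to rank $d$ in Step 3 rests on an idea of \cite{ANT20}: the tail of the logarithm involves only $q^m$th powers, so it lies in a subspace of dimension $d$. That paper uses it to obtain a determinant formula for $\zeta_L(n)$, and we do not claim the mere existence of such a formula as new.

What we add is the following:
\begin{itemize}
\item the presentation of the lattice by convergent symbols, the conditions (B1) and (B2), and a single functional equation;
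\item the formula for each individual Artin representation, including non-abelian and modular ones;
\item its $v$-adic form with the same constant;
\item the converse.
\end{itemize}
We do not determine the constant $c$ for a basis of $\cB_n(V)$, and we do not address the non-vanishing of $L_v(V,n)$.

\end{document}
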